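\documentclass[12pt,letterpaper]{article}
\usepackage{amsfonts,amssymb,amsmath,latexsym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]

\newenvironment{proof}{{\bf Proof.}}{$\quad\blacksquare$\medskip}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cc}{\mathfrak{c}}

\begin{document}

\title{A nonseparable Banach space that $\omega_1$ hyperplanes cannot cover}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that, consistently, there is a compact space $K$ such that the nonseparable Banach space $C(K)$ cannot be covered by $\omega_1$ hyperplanes. This answers a question of G\l odkowski and Koszmider. Such a $K$ exists under $\square_{\omega_1}+MA_{\omega_2}$, and $C(K)$ has no quotient of density $\omega_1$. After adding Cohen reals, $C(K)$ also contains an overcomplete set of size $\omega_2$ (i.e. every subset of it of size $\omega_2$ is linearly dense).
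\end{abstract}

\section{Introduction}

A {\it hyperplane} of a real Banach space $X$ is the kernel of a non-zero bounded functional. Countably many hyperplanes never cover $X$, while $\cc$ of them always do if $\dim X\geq 2$. By an argument of Klee \cite{klee}, a separable space needs $\cc$ of them. Nonseparable spaces tend to be easier to cover. In \cite{gk}, G\l odkowski and Koszmider proved that $\omega_1$ hyperplanes suffice for many classes of nonseparable spaces, and that it is consistent with any size of the continuum that they suffice for all nonseparable spaces. They asked whether this last statement is a theorem of $ZFC$. We prove that it is not. Our example is of the form $C(K)$, has density $\omega_2$ and is compatible with Martin's Axiom.

A space has a {\it small diagonal} \cite{hus} if every uncountable set of pairs of distinct points has an uncountable subset whose closure misses the diagonal. As observed in \cite{gk}, the dual ball of a counterexample must have a small diagonal. Since compact spaces with a small diagonal are metrizable under $CH$ \cite{js} and under $PFA$ \cite{dp}, there is no counterexample under these axioms, and so the question is independent of $ZFC$. Note that for $C(K)$ the covering problem asks for much more than a small diagonal in $K$. We have to deal with arbitrary signed measures instead of pairs of points, and one function has to detect all of $\omega_1$ given measures instead of uncountably many of them.

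A set $Y\subseteq X$ is {\it overcomplete} if $|Y|$ is the density of $X$ and every subset of $Y$ of size $|Y|$ is linearly dense in $X$. These sets were studied in nonseparable spaces by Russo and Somaglia \cite{rs} and by Koszmider \cite{kos}. To our knowledge all the examples found so far have size at most $\omega_1$. We get a consistent one of size $\omega_2$.

The space $K$ is an inverse limit resembling that of de la Vega \cite{vega}, who adapts a lifting technique of Kunen \cite{kun}. Each step splits the space into two closed pieces, and all the translates of this splitting under a countable group are added with it, so that the action lifts. In \cite{vega} this serves to preserve homeomorphisms. Here we use the orbit as a supply of copies of the splitting: by choosing translates in general position, we recover any old clopen set from later steps, up to errors with disjoint supports. As $CH$ has to fail, we use finite approximations. These are a variant of the conditions of Baumgartner and Shelah \cite{bs} (see also \cite{jso,bk}), and our amalgamation argument follows theirs. Besides the group, the difference is that we only control the intersections of pairs having a common upper bound. Controlling all pairs produces a scattered space, which is of no use here.

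Section \ref{terms} collects the facts we need about Banach spaces and about $\omega_2$. Section \ref{lifting} contains the two lemmas on finite approximations. The space is built in Section \ref{main}, and the results announced above are derived in Section \ref{apps}.

\section{General Facts and Terminology}\label{terms}

We begin with Klee's argument.

\begin{lemma}\label{klee}
A separable Banach space cannot be covered by fewer than $\cc$ hyperplanes.
\end{lemma}

\begin{proof}
Let $\{e_n:n\in\omega\}$ be dense in the unit ball and let $x(t)=\sum_n t^ne_n$ for $|t|<1$. If $\mu$ is a non-zero functional then $\mu(x(t))$ is a non-zero power series, so it has only countably many zeros. Hence fewer than $\cc$ hyperplanes miss some $x(t)$.
\end{proof}

\begin{definition}
An {\it overcomplete system} in a Banach space $X$ is a sequence $\langle C_\beta:\beta\in\omega_2\rangle$ of separable closed subspaces such that $\bigcup_{\beta\in I}C_\beta$ is linearly dense in $X$ for every $I\subseteq\omega_2$ of size $\omega_2$.
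\end{definition}

\begin{lemma}\label{detect}
Suppose $\langle C_\beta:\beta\in\omega_2\rangle$ is an overcomplete system in $X$ and $\mu_\alpha\in X^*\setminus\{0\}$ for $\alpha\in\omega_1$. Then there is a $\beta$ such that no $\mu_\alpha$ vanishes identically on $C_\beta$.
\end{lemma}

\begin{proof}
Each $\mu_\alpha$ vanishes on at most $\omega_1$ of the $C_\beta$'s.
\end{proof}

The next result says that such a space contains no copy of $\ell_1(\omega_1)$.

\begin{lemma}\label{noell}
Suppose $X$ has an overcomplete system, $d_\alpha\in X$ for $\alpha\in\omega_1$, and $\delta>0$. Then there are reals $a_\alpha$, all but finitely many of them zero, with $\sum|a_\alpha|=1$ and $\|\sum a_\alpha d_\alpha\|<\delta$.
\end{lemma}

\begin{proof}
Suppose not. Let $\lambda$ be the usual product measure on $\{-1,1\}^{\omega_1}$ and let $r_\alpha$ be the coordinate functions. Then $d_\alpha\mapsto r_\alpha$ defines an operator of norm at most $1/\delta$ from the span of the $d_\alpha$'s into $L_\infty(\lambda)$. Since $L_\infty(\lambda)$ is injective (see \cite[Section 4.3]{ak}), it extends to a bounded $T:X\rightarrow L_\infty(\lambda)$. Let $\mu_\alpha(x)=\int T(x)r_\alpha\,d\lambda$, so that $\mu_\alpha(d_\alpha)=1$. By Bessel's inequality, for each $x$ only countably many $\mu_\alpha(x)$ are non-zero. Thus all but countably many $\mu_\alpha$'s vanish on any given separable subspace, contradicting Lemma \ref{detect}.
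\end{proof}

The following notion comes from \cite{bs}.

\begin{definition}
A function $F:[\omega_2]^2\rightarrow[\omega_2]^{\leq\omega}$ with $F\{\alpha,\beta\}\subseteq\min\{\alpha,\beta\}$ has {\it property} $\Delta$ if every uncountable family of finite subsets of $\omega_2$ has distinct members $a,a'$ such that for all $\alpha\in a\setminus a'$, $\beta\in a'\setminus a$ and $\tau\in a\cap a'$:

$\Delta1)$ if $\tau<\alpha,\beta$ then $\tau\in F\{\alpha,\beta\}$,

$\Delta2)$ if $\tau<\beta$ then $F\{\alpha,\tau\}\subseteq F\{\alpha,\beta\}$,

$\Delta3)$ if $\tau<\alpha$ then $F\{\beta,\tau\}\subseteq F\{\alpha,\beta\}$.
\end{definition}

We quote a theorem of Todorcevic \cite[Chapter 7]{tod}.

\begin{lemma}\label{rho}
Assume $\square_{\omega_1}$. There is a $\rho:[\omega_2]^2\rightarrow\omega_1$ such that the set $\{\alpha<\beta:\rho(\alpha,\beta)\leq\nu\}$ is countable for all $\beta\in\omega_2$ and $\nu\in\omega_1$, and such that the function given for $\alpha<\beta$ by
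$$F\{\alpha,\beta\}=\{\xi<\alpha:\rho(\xi,\alpha)\leq\rho(\alpha,\beta)\}$$
has property $\Delta$.
\end{lemma}

From now on $\rho$ and $F$ are fixed, and we put $F\{\alpha,\alpha\}=\emptyset$. We say that $J\subseteq\omega_2$ {\it captures} $\zeta$ if $\zeta<\min J$ and $\zeta\in F\{\alpha,\beta\}$ for all distinct $\alpha,\beta\in J$.

\begin{lemma}\label{capture}
For every $\zeta\in\omega_2$, every $I\subseteq\omega_2$ of size $\omega_2$ has a subset of size $\omega_2$ which captures $\zeta$. This remains true, with the same $F$, in any extension of the universe preserving $\omega_1$ and $\omega_2$.
\end{lemma}

\begin{proof}
Shrinking $I$, we may assume that $\zeta<\min I$ and that $\rho(\zeta,\beta)$ has a constant value $\nu$ for $\beta\in I$. The set mapping $\beta\mapsto\{\alpha\in I\cap\beta:\rho(\alpha,\beta)\leq\nu\}$ has countable values. So by Hajnal's free set theorem \cite{haj} there is a $J\subseteq I$ of size $\omega_2$ with $\rho(\alpha,\beta)>\nu$ for all $\alpha<\beta$ in $J$. This $J$ captures $\zeta$. We only used the countability clause of Lemma \ref{rho}, which persists to extensions.
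\end{proof}

\section{Lifting Patterns}\label{lifting}

Let $G$ be the free group on countably many generators. It acts on $T=\omega_2\times G$ by $g(\alpha,h)=(\alpha,gh)$. The {\it level} of $t=(\alpha,h)$ is $\ell(t)=\alpha$. Each $t\in T$ will name a clopen set, and we describe the inclusions between these sets by a partial order. Two elements of a partial order are {\it bounded} if they have a common upper bound.

\begin{definition}
A {\it pattern} $p$ consists of a finite $a_p\subseteq\omega_2$ and a $G$-invariant partial order $\preceq_p$ on $a_p\times G$ such that:

P1) Every element has finitely many predecessors, and $s\prec_p t$ implies $\ell(s)<\ell(t)$.

P2) If $s,t$ are bounded and incomparable and $z\preceq_p s,t$, then there is an $e$ with $z\preceq_p e\preceq_p s,t$ and $\ell(e)\in F\{\ell(s),\ell(t)\}$.
\end{definition}

\begin{definition}
For patterns $p$ and $q$ we write $q\leq p$ if $a_p\subseteq a_q$, ${\preceq_p}\subseteq{\preceq_q}$, and whenever $s,t$ are bounded in $p$ and $z\preceq_q s,t$, there is an $e$ with $z\preceq_q e\preceq_p s,t$. We write $\PP$ for the set of patterns with this order.
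\end{definition}

It is immediate that $\leq$ is transitive. A pattern is determined by the finite sets of predecessors of the points $(\alpha,1)$, so there are only countably many patterns with a given $a_p$. Also, any level can be added to a pattern by leaving its elements incomparable with everything else.

The next result puts a given element below suitable translates of later ones, with no other overlap between them. It applies no matter what $p$ already says about the levels involved.

\begin{lemma}\label{lift}
Suppose $p$ is a pattern, $\zeta\in a_p$, $n\geq2$ and $\{\beta_1,\dots,\beta_n\}\subseteq a_p$ captures $\zeta$. Then there are $q\leq p$ and $g_1,\dots,g_n\in G$ such that for $k\neq l$ the elements $(\beta_k,g_k)$ and $(\beta_l,g_l)$ are bounded in $q$, and their common lower bounds in $q$ are exactly the $z\preceq_q(\zeta,1)$.
\end{lemma}

\begin{proof}
By P1) there is a subgroup $H$, generated by finitely many of the free generators, such that the second coordinates of any two elements comparable in $p$ lie in the same left coset of $H$. Let $g_1,\dots,g_n$ be distinct free generators outside $H$ and fix $\theta>\max a_p$. For $h\in G$ and $1\leq k\leq n$ put
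$$\kappa_h=(\zeta,h),\qquad c_{h,k}=(\beta_k,hg_k),\qquad d_h=(\theta,h).$$
Let $a_q=a_p\cup\{\theta\}$ and let $\preceq$ be the order generated by $\preceq_p$ and the relations $\kappa_h\prec c_{h,k}\prec d_h$. It is $G$-invariant and it increases levels.

Call the sets $a_p\times hH$ {\it cells}. For each pair $(h,k)$ draw an {\it arrow} from the cell of $\kappa_h$ to the cell of $c_{h,k}$; we call $\kappa_h$ its tail and $c_{h,k}$ its head. A non-trivial path without backtracking spells a reduced word of $H*\langle g_1,\dots,g_n\rangle$ which is not in $H$. So, ignoring directions, the cells and arrows form a forest, without loops or multiple edges.

All tails have level $\zeta$ and all heads have level greater than $\zeta$, so an increasing chain can cross at most one arrow. Hence for $x,y\in a_p\times G$ we have $x\preceq y$ if and only if one of the following holds:

a) $x,y$ lie in the same cell and $x\preceq_p y$.

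b) There is an arrow from the cell of $x$ to the cell of $y$, its tail is $\succeq_p x$ and its head is $\preceq_p y$.

\noindent In particular P1) holds.

Suppose $s,t$ lie in a cell $V$ and $z\preceq s,t$. If $z\notin V$ then b) holds for $(z,s)$ and for $(z,t)$ with the same arrow, and its head is a common lower bound of $s,t$ above $z$. So in any case there is an $e\in V$ with $z\preceq e\preceq_p s,t$. Pairs which are bounded in $p$ lie in one cell, so this gives the last clause of $q\leq p$. Combined with P2) for $p$, it also gives P2) in $q$ for such pairs.

To verify P2) in general, let $s,t$ be incomparable with $z\preceq s,t\preceq u$. The $d_h$'s are maximal, so $s,t\in a_p\times G$. There are two cases.

i) $u$ lies in a cell $V$. We show that $s,t$ are bounded in $p$. This is clear if both are in $V$. So suppose that $s$ lies in a cell $W\neq V$, and let $\kappa$ and $c$ be the tail and head of the arrow from $W$ to $V$. Then $s\preceq_p\kappa$. If $t\in W$ then $t\preceq_p\kappa$ as well and we are done. Otherwise, delete this arrow from the forest. The cell of $t$ is left on the side of $V$. The cell of $z$ is either $W$ or has an arrow into $W$, so it is left on the side of $W$. Thus $z\preceq t$ holds by b) through the deleted arrow. This gives $s\preceq\kappa\preceq c\preceq t$, a contradiction.

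ii) $u=d_h$. Then $s\preceq c_{h,k}$ and $t\preceq c_{h,l}$ for some $k,l$. If $k=l$, or if one of $s,t$ is below $\kappa_h$, then case i) applies with $c_{h,k}$ or $c_{h,l}$ in place of $u$. So assume otherwise, and let $V_0$, $V_k$, $V_l$ be the cells of $\kappa_h$, $c_{h,k}$, $c_{h,l}$. By b), neither $s$ nor $t$ lies in $V_0$. Hence after deleting $V_0$ from the forest, the cell of $s$ is in the component of $V_k$, and the cell of $t$ is in the different component of $V_l$. The cell of $z$ is equal or adjacent to both of these cells. It follows that $z\in V_0$, $s\in V_k$ and $t\in V_l$. Now b) gives $z\preceq\kappa_h$, $c_{h,k}\preceq s$ and $c_{h,l}\preceq t$. So $s=c_{h,k}$ and $t=c_{h,l}$, and since $\zeta\in F\{\beta_k,\beta_l\}$ we can take $e=\kappa_h$.

Thus $q$ is a pattern. For $k\neq l$ the elements $c_{1,k}$ and $c_{1,l}$ are below $d_1$ and above $\kappa_1$, and the argument of case ii) shows that all their common lower bounds are below $\kappa_1$.
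\end{proof}

\begin{lemma}\label{ccc}
$\PP$ is ccc.
\end{lemma}

\begin{proof}
Fix an uncountable set of patterns. Thinning it out, we may assume that the sets $a_p$ are distinct and form a $\Delta$-system with root $R$. We may also assume that the increasing bijection between any two of them fixes $R$ and induces an isomorphism of the orders. Finally, discarding countably many patterns, we may assume that $a_p\setminus R$ misses $F\{\sigma,\tau\}$ for all $\sigma,\tau\in R$. Choose $p,p'$ in our set such that $a=a_p$ and $a'=a_{p'}$ satisfy $\Delta1)$--$\Delta3)$.

Let $\preceq$ be the order on $(a\cup a')\times G$ generated by $\preceq_p$ and $\preceq_{p'}$. These two orders agree on $R\times G$. So $\preceq$ restricts to each of them, and an element of one side is below an element of the other side exactly when some element of $R\times G$ lies between them. Clearly $\preceq$ is $G$-invariant and satisfies P1). The map which fixes $a\times G$ and sends $a'\times G$ onto it by the isomorphism preserves $\preceq$. Therefore two elements of $a\times G$ which are bounded in $\preceq$ are already bounded in $p$, and likewise for $p'$.

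Let $s,t$ be bounded and let $z\preceq s,t$. By symmetry there are only two cases.

i) $s,t\in a\times G$. We claim that $z\preceq e\preceq s,t$ for some $e\in a\times G$. We may assume $z\notin a\times G$. Then there are $\sigma,\tau\in R\times G$ with $z\preceq\sigma\preceq s$ and $z\preceq\tau\preceq t$. These two are bounded, and hence bounded in $p'$. If they are comparable let $e$ be the smaller one. Otherwise P2) for $p'$ gives an $e$ with $z\preceq e\preceq\sigma,\tau$ and $\ell(e)\in a'\cap F\{\ell(\sigma),\ell(\tau)\}\subseteq R$. This proves the claim. The claim gives the last clause in the definition of extending $p$, and together with P2) for $p$ it gives P2) for $s,t$.

ii) $\ell(s)\in a\setminus R$ and $\ell(t)\in a'\setminus R$. Here we only have to check P2), so let $s,t$ be incomparable. By symmetry assume $z\in a\times G$, and fix $\tau\in R\times G$ with $z\preceq\tau\prec t$. Then $s,\tau$ are bounded in $p$ and $s\not\preceq\tau$. If $\tau\prec s$ then $\ell(\tau)\in F\{\ell(s),\ell(t)\}$ by $\Delta1)$, and we take $e=\tau$. Otherwise P2) for $p$ gives an $e$ with $z\preceq e\preceq s,\tau$ and $\ell(e)\in F\{\ell(s),\ell(\tau)\}$. Since $\ell(\tau)<\ell(t)$, $\Delta2)$ shows that $\ell(e)\in F\{\ell(s),\ell(t)\}$.

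So $\preceq$ defines a pattern extending both $p$ and $p'$.
\end{proof}

\section{Main Construction}\label{main}

We assume $\square_{\omega_1}$. We construct a Boolean algebra $B$ with an action of $G$, together with subalgebras $B_\beta$ for $\beta\in\omega_2$. Let $K$ be the Stone space of $B$, whose clopen sets we identify with the elements of $B$. Let $C_\beta\subseteq C(K)$ be the closed linear span of $\{1_U:U\in B_\beta\}$. The following will hold:

i) $K$ has weight $\omega_2$.

ii) Each $B_\beta$ is generated by the orbit of a single clopen set.

iii) If $I\subseteq\omega_2$ has size $\omega_2$ then $\bigcup_{\beta\in I}B_\beta$ generates $B$.

iv) For every $U\in B$ there is an $m\in\omega$ with the following property. Every $I\subseteq\omega_2$ of size $\omega_2$ has a subset $J$ of size $\omega_2$ such that, for each finite $S\subseteq J$, there are $U_\beta\in B_\beta$ ($\beta\in S$) with no point of $K$ in more than $m$ of the sets $U\triangle U_\beta$.

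v) $\langle C_\beta:\beta\in\omega_2\rangle$ is an overcomplete system in $C(K)$.

\medskip
All we need is a filter $\Gamma\subseteq\PP$ satisfying two conditions:

\medskip
{\bf C1)} Every $\alpha\in\omega_2$ belongs to $a_p$ for some $p\in\Gamma$.

{\bf C2)} Whenever $n\geq2$ and $\{\beta_1,\dots,\beta_n\}$ captures $\zeta$, there are $q\in\Gamma$ and $g_1,\dots,g_n\in G$ such that for $k\neq l$ the elements $(\beta_k,g_k)$ and $(\beta_l,g_l)$ are bounded in $q$, and their common lower bounds in $q$ are exactly the $z\preceq_q(\zeta,1)$.

\medskip
By Lemma \ref{lift} this amounts to meeting $\omega_2$ dense sets. So by Lemma \ref{ccc} such a $\Gamma$ exists under $MA_{\omega_2}$, and in any case it can be added by a ccc forcing of size $\omega_2$.

Let $\preceq$ be the union of the orders $\preceq_p$ for $p\in\Gamma$. This is a $G$-invariant partial order on $T$. For $t\in T$ let $b_t=\{s\in T:s\preceq t\}$, and let $B$ be the algebra of subsets of $T$ generated by the $b_t$'s. Then $G$ acts on $B$, with $gb_t=b_{gt}$. Let $B_\beta$ be generated by $\{b_t:\ell(t)=\beta\}$. Now ii) is clear, and i) holds because the $b_t$'s are distinct.

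In terms of inverse limits the picture is as follows. Let $K_\beta$ be the Stone space of the algebra generated by $\bigcup_{\alpha<\beta}B_\alpha$, so that $K$ is the limit of the $K_\beta$'s. Let $A_1$ and $A_0$ be the images in $K_\beta$ of $b_{(\beta,1)}$ and of its complement. Then $K_{\beta+1}$ is a closed invariant subspace of
$$\{(x,\varphi)\in K_\beta\times2^G:x\in gA_{\varphi(g)}\mbox{ for all }g\in G\},$$
which is the lifting used in \cite{vega}, except that $A_0\cap A_1$ need not be a single point.

The remaining properties all come from the following one:

\medskip
$(*)$ If $t\in T$ and $S$ is a finite set with at least two elements which captures $\ell(t)$, then there are $c_\beta\in T$ ($\beta\in S$) with $\ell(c_\beta)=\beta$ and $b_{c_\beta}\cap b_{c_{\beta'}}=b_t$ for all distinct $\beta,\beta'\in S$.

\medskip
\noindent To see this we may assume, by invariance, that $t=(\zeta,1)$. Take the $q\in\Gamma$ and the elements $c_{\beta_k}=(\beta_k,g_k)$ given by C2). Then $b_t\subseteq b_{c_\beta}$ for all $\beta\in S$. Conversely, if $z\preceq c_\beta,c_{\beta'}$ with $\beta\neq\beta'$, then this holds in some $r\in\Gamma$ with $r\leq q$. Since $c_\beta,c_{\beta'}$ are bounded in $q$, there is an $e$ with $z\preceq_r e\preceq_q c_\beta,c_{\beta'}$. Thus $z\preceq e\preceq t$.

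Property iii) follows at once from $(*)$ and Lemma \ref{capture}.

For iv), write $U=\Phi(b_{t_1},\dots,b_{t_m})$ for a Boolean term $\Phi$, with $m\geq1$. Given $I$, apply Lemma \ref{capture} $m$ times to get $J\subseteq I$ of size $\omega_2$ which captures every $\ell(t_j)$. Let $S\subseteq J$ be finite; we may assume $|S|\geq2$. For each $j$ let $c^j_\beta$ ($\beta\in S$) be given by $(*)$ for $t_j$, and put $U_\beta=\Phi(b_{c^1_\beta},\dots,b_{c^m_\beta})\in B_\beta$. Then
$$U\triangle U_\beta\subseteq\bigcup_{j=1}^m\left(b_{c^j_\beta}\setminus b_{t_j}\right).$$
For fixed $j$ the sets $b_{c^j_\beta}\setminus b_{t_j}$ ($\beta\in S$) are pairwise disjoint, so iv) holds.

Note that in the situation of iv), if $w_\beta\geq0$ and $\sum_{\beta\in S}w_\beta=1$, then
\begin{equation}\label{average}
\Big\|1_U-\sum_{\beta\in S}w_\beta1_{U_\beta}\Big\|\leq m\cdot\max_{\beta\in S}w_\beta.
\end{equation}
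Taking $S$ large and equal weights, we see that $1_U$ is in the closed span of $\bigcup_{\beta\in I}C_\beta$. The $1_U$'s are linearly dense in $C(K)$ and each $B_\beta$ is countable, so this proves v).

Finally, $(*)$ is a statement about $B$ and $F$ which passes to every extension of the universe. Hence by Lemma \ref{capture}, i)--v) remain true in any extension preserving $\omega_1$ and $\omega_2$, provided that $K$ is recomputed there as the Stone space of $B$.

\section{Applications}\label{apps}

In this section $K$ is the space of Section \ref{main}. It is available under $\square_{\omega_1}+MA_{\omega_2}$. It is also available in a ccc extension of $L$ and in all further ccc extensions, so everything below is consistent relative to $ZFC$. In particular all the theorems except Theorem \ref{over} hold in models of $MA$, with $\cc=\omega_2$ or larger.

\begin{theorem}\label{cover}
$C(K)$ has density $\omega_2$ and cannot be covered by $\omega_1$ hyperplanes.
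\end{theorem}

\begin{proof}
The density is $\omega_2$ by i). We first check that $CH$ fails. Given pairs $x_\alpha\neq y_\alpha$ ($\alpha\in\omega_1$) in $K$, apply Lemma \ref{detect} to the functionals $f\mapsto f(x_\alpha)-f(y_\alpha)$. We get a $\beta$ such that $\omega_1$ is the union of the countably many sets $\{\alpha:x_\alpha\in U,\ y_\alpha\notin U\}$ with $U\in B_\beta$. So $K$ has a small diagonal. As $K$ is not metrizable, $\cc>\omega_1$ by \cite{js}.

Now let $\mu_\alpha$ ($\alpha\in\omega_1$) be arbitrary non-zero functionals. By Lemma \ref{detect} there is a $\beta$ such that every $C_\beta\cap\ker\mu_\alpha$ is a hyperplane of $C_\beta$. By Lemma \ref{klee} these do not cover $C_\beta$.
\end{proof}

The first paragraph of this proof shows that $K$ is $\sigma$-sD in the sense of Dow and Hart, who ask in \cite{dh} whether such compact spaces must be metrizable. So the answer is consistently no, even under $MA$.

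\begin{theorem}
$C(K)$ is not a union of $\omega_1$ proper closed subspaces. In particular it has no quotient of density $\omega_1$, and no $\omega_1$-sequence of non-zero functionals on it is weak$^*$ convergent to $0$.
\end{theorem}

\begin{proof}
Every proper closed subspace lies in a hyperplane, so the first statement follows from Theorem \ref{cover}. A space of density $\omega_1$ is a union of $\omega_1$ separable closed subspaces, and their preimages under a quotient map would be proper closed subspaces covering $C(K)$. If $\langle\mu_\alpha:\alpha\in\omega_1\rangle$ is weak$^*$ null, then for each $f$ we have $\mu_\alpha(f)=0$ for all large $\alpha$, so the kernels cover $C(K)$.
\end{proof}

\begin{theorem}\label{over}
After adding $\omega_2$ Cohen reals, $C(K)$ contains an overcomplete set of size $\omega_2$.
\end{theorem}

\begin{proof}
Let $D_\beta$ be the countable set of rational linear combinations of the $1_U$'s with $U\in B_\beta$. A condition is a function $q$ defined on a finite subset of $\omega_2$, with $q(\beta)=(d,\varepsilon)$ for some $d\in D_\beta$ and some rational $\varepsilon>0$. We put $q'\leq q$ if, whenever $q(\beta)=(d,\varepsilon)$, the value $q'(\beta)=(d',\varepsilon')$ is defined and $\|d'-d\|+\varepsilon'\leq\varepsilon$. This is a finite support product of $\omega_2$ countable atomless posets, so it is equivalent to adding $\omega_2$ Cohen reals. It adds vectors $x_\beta\in C_\beta$, and a condition with $q(\beta)=(d,\varepsilon)$ forces $\|\dot x_\beta-d\|\leq\varepsilon$.

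Suppose $q$ forces that $\dot I\subseteq\omega_2$ has size $\omega_2$. Fix $U\in B$ and $\eta>0$. We will find an extension of $q$ forcing that $1_U$ is within $\eta$ of the span of $\{\dot x_\beta:\beta\in\dot I\}$. This shows that any $\omega_2$ of the $x_\beta$'s are linearly dense. Since the density of $C(K)$ is $\omega_2$, it follows that $\{x_\beta:\beta\in\omega_2\}$ has size $\omega_2$ and is overcomplete.

There are a set $I$ of size $\omega_2$ and conditions $q_\beta\leq q$ ($\beta\in I$) such that $\beta\in dom(q_\beta)$ and $q_\beta$ forces $\beta\in\dot I$. Shrinking $I$, we may assume that the domains form a $\Delta$-system whose root is disjoint from $I$, that the $q_\beta$'s agree on the root, and that $q_\beta(\beta)=(d_\beta,\varepsilon)$ with $\varepsilon$ independent of $\beta$. Take $m$ and $J\subseteq I$ as in iv). Choose $n$ and a rational $\delta$ with $0<\delta\leq\varepsilon/2$ such that $4\delta/\varepsilon+m/n<\eta$.

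Apply Lemma \ref{noell} to the $d_\beta$'s indexed by each of $n$ pairwise disjoint uncountable subsets of $J$, and average the results. We get a finite $S\subseteq J$ and non-zero reals $a_\beta$ ($\beta\in S$) with
$$\sum_{\beta\in S}|a_\beta|=1,\qquad|a_\beta|\leq\frac1n,\qquad\Big\|\sum_{\beta\in S}a_\beta d_\beta\Big\|<\delta.$$
Let $U_\beta$ ($\beta\in S$) be given by iv), and put
$$d'_\beta=d_\beta+\frac{\varepsilon}{2}\,{\rm sgn}(a_\beta)\,1_{U_\beta}\in D_\beta.$$
Let $q'$ be obtained from $\bigcup_{\beta\in S}q_\beta$ by changing its value at each $\beta\in S$ to $(d'_\beta,\delta)$. Then $q'\leq q_\beta$ for all $\beta\in S$, so $q'$ forces $S\subseteq\dot I$. By (\ref{average}) it also forces
$$\Big\|\frac2\varepsilon\sum_{\beta\in S}a_\beta\dot x_\beta-1_U\Big\|\leq\frac{4\delta}{\varepsilon}+\Big\|\sum_{\beta\in S}|a_\beta|1_{U_\beta}-1_U\Big\|\leq\frac{4\delta}{\varepsilon}+\frac mn<\eta,$$
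as required.
\end{proof}

Because each step adds a single orbit, we also get a purely algebraic version.

\begin{theorem}\label{algebra}
$B$ is not a union of fewer than $\omega_2$ proper $G$-invariant subalgebras.
\end{theorem}

\begin{proof}
One of the subalgebras would contain $b_{(\beta,1)}$, and hence all of $B_\beta$, for $\omega_2$ many $\beta$'s. By iii) it would be $B$.
\end{proof}

One of any $\omega_1$ hyperplanes covering a space would contain $\omega_2$ elements of an overcomplete set of size $\omega_2$, which is impossible. So under $CH$ or $PFA$ there are no such sets, and their existence is also independent of $ZFC$. We do not know whether there can be an overcomplete set of size $\omega_3$. Nor do we know whether the group can be dropped from Theorem \ref{algebra}. That would give an infinite Boolean algebra which is not the union of an increasing chain of proper subalgebras of length $\omega$ or $\omega_1$, a problem going back to Koppelberg \cite{kop}.

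\end{document}
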